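# Bias implies low rank with polynomial bounds in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Green and Tao proved that a biased polynomial of degree $d<p$ on $\mathbb F_p^n$ has bounded rank. The optimal bound in that range is now known, but for $p\le d$ the general bounds have remained of Ackermann type. We prove that, for every prime $p$, bias at least $p^{-r}$ implies rank at most polynomial in $r$. We also prove Green and Tao's inverse theorem for polynomial phases with polynomial bounds throughout their range, and with quasipolynomial bounds in every characteristic.

## 1. Introduction

Let $V=\mathbb F_p^n$, $e(t)=e^{2\pi it}$, $e_p(a)=e(a/p)$ and $D_hP(x)=P(x+h)-P(x)$. A function on $V$ has degree at most $d$ if all its $(d+1)$-fold differences vanish. It is a *classical* polynomial if it takes values in $\mathbb F_p$, and a *non-classical* polynomial if it takes values in $\mathbb R/\mathbb Z$.

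Let $P$ be classical of degree at most $d$. Following [GT], $\operatorname{rank}_{d-1}(P)$ is the least number of classical polynomials of degree less than $d$ whose values determine $P$. The *strength* $\operatorname{str}_d(P)$ is the least $s$ for which
$$P=A_1B_1+\dots+A_sB_s+R$$
as functions, where $A_i,B_i,R$ are classical of degree less than $d$ and $\deg A_i+\deg B_i\le d$. Thus $\operatorname{rank}_{d-1}(P)\le 2\operatorname{str}_d(P)+1$.

### Previous results

**Bias and rank.** Suppose $|\mathbb E\,e_p(P)|\ge p^{-r}$. The main theorem of Green and Tao [GT] bounds the rank of $P$ independently of $n$ when $p>d$.

- For $p>d$, Janzer [J] and Milićević [M1] obtained bounds polynomial in $r$. Moshkovitz and Zhu [MZ] obtained a quasi-linear bound, and Chen and Ye [CY] a linear one. These results concern multilinear forms, and one returns to $P$ by dividing by $d!$.
- For $p\le d$, Kaufman and Lovett [KL] proved the theorem with an Ackermann-type bound. Haramaty and Shpilka [HS] gave explicit bounds in degrees 3 and 4. For general $d$, I know of no bound better than Ackermann type.

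**The inverse theorem.** Suppose $\deg P\le k$ and $\|e_p(P)\|_{U^{d+1}}\ge\delta$. For $d,k<p$, Green and Tao showed that $e_p(P)$ correlates with a phase of degree at most $d$.

- Milićević and Ranđelović obtained a polynomial bound for $k=d+1$ (see [MM]). Milo and Moshkovitz [MM] obtained nearly polynomial bounds for $k=d+2$, and for homogeneous $P$ with $k<2d+2$.
- For arbitrary bounded functions, polynomial bounds are known for $U^3$ [GGMT] and $U^4$ [GP]. Quasipolynomial bounds are known when $p\ge d+1$ [M2].
- For $p\le d$, Tao and Ziegler [TZ] proved the qualitative theorem with non-classical phases. Quantitative versions cover only small $d$ (see [M2, §1.1]).

### New results

**Theorem 1.** Let $d\ge2$, let $p$ be any prime, and let $P$ be a classical polynomial of degree at most $d$. If $|\mathbb E\,e_p(P)|\ge p^{-r}$ with $r\ge1$, then
$$\operatorname{str}_d(P),\ \operatorname{rank}_{d-1}(P)\ \le\ C_d\,r^{c_d},\qquad c_d=2^{d^2/3}.$$
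The constant $C_d$ depends only on $d$.

The new case is $p\le d$. I do not obtain a linear bound there.

**Theorem 2.** Let $d,k\ge1$ and $0<\delta\le1$.

(a) Let $k<p$, and let $P$ be classical of degree at most $k$ with $\|e_p(P)\|_{U^{d+1}}\ge\delta$. Then some classical $Q$ of degree at most $d$ satisfies
$$|\mathbb E\,e_p(P-Q)|\ge\delta^{C_k},$$
where $C_k$ depends only on $k$.

(b) Let $p$ be any prime, and let $P$ be non-classical of degree at most $k$ with $\|e(P)\|_{U^{d+1}}\ge\delta$. Then some non-classical $Q$ of degree at most $d$ satisfies
$$|\mathbb E\,e(P-Q)|\ge\exp\bigl(-C\log_2^{C}(2/\delta)\bigr),\qquad C=C(p,k).$$

Part (a) is the polynomial Gowers inverse conjecture for all the phases treated in [GT]. It is optimal apart from the value of $C_k$, since the correlation never exceeds the Gowers norm.

The proof of Theorem 1 also improves the Ramsey-theoretic $o(1)$ estimate in [GT] for the elementary symmetric polynomials $S_d$. For $d=4$ a stronger, exponential estimate is known [LMS].

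**Corollary 3.** If $d\ge4$ is a power of two and $R:\mathbb F_2^n\to\mathbb F_2$ has degree less than $d$, then $|\mathbb E(-1)^{S_d+R}|=O_d(\exp(-n^{c}))$ for some $c=c(d)>0$.

The main new ingredient replaces division by $d!$. For symmetric multilinear forms $a,b,s$, define
$$(a*b)(x)=\sum_I a(x_I)b(x_{I^c}),\qquad \gamma_l(s)(x)=\sum_{\{I_1,\dots,I_l\}}s(x_{I_1})\cdots s(x_{I_l}).$$
The first sum is over sets of arguments whose size is the arity of $a$. The second is over unordered partitions of the arguments into $l$ sets whose size is the arity of $s$. Scalars count as forms of arity zero, and $\gamma_0=1$. The product $*$ is commutative and associative.

The *partition rank* $\operatorname{PR}(T)$ of a multilinear form $T$ is the least number of products $a(x_I)b(x_{I^c})$ of multilinear forms, with $I$ and $I^c$ nonempty, that sum to $T$.

**Theorem 4.** Over any field, let $T$ be a symmetric $d$-linear form with $d\ge2$ and $\operatorname{PR}(T)\le r$. Then
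$$T=\sum_{i=1}^t\sum_{l\ge1}\gamma_l(s_i)*b_{il},\qquad t=O_d(r^{\kappa_d}),\quad \kappa_d=2^{\lfloor d/2\rfloor-1},$$
where all $s_i$ and $b_{il}$ are symmetric and each $s_i$ has arity between $1$ and $d/2$.

Tao and Ziegler [TZ] used these operations and proved a qualitative theorem of this kind for derivatives of classical polynomials.

### Results used

**(T1)** [CY, Theorem 1.1] Let $T$ be $d$-linear over $\mathbb F_p$, with $d\ge2$. If
$$\mathbb E\,e_p(T)=\Pr[T(x_1,\dots,x_{d-1},\cdot)=0]\ge p^{-r},$$
then $\operatorname{PR}(T)=O_d(r)$. Using the polynomial bound of [M1] instead would still give Theorem 1, Theorem 2(b) and Corollary 3, with worse exponents.

**(T2)** (Warning's second theorem.) If polynomials over $\mathbb F_p$ have a common zero and their degrees sum to $D$, then their common zeros have density at least $p^{-D}$.

**(T3)** [TV, Chapter 11] We have $|\mathbb Ef|\le\|f\|_{U^2}\le\|f\|_{U^3}\le\cdots$. Moreover, with $\mathcal C$ denoting complex conjugation,
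$$\Bigl|\mathbb E_{x,h}\prod_{\omega\in\{0,1\}^{d+1}}\mathcal C^{|\omega|}f_\omega(x+\omega\cdot h)\Bigr|\le\prod_\omega\|f_\omega\|_{U^{d+1}}.$$

**(T4)** [TZ, §1] Identify $V$ with $\{0,\dots,p-1\}^n$. The non-classical polynomials of degree at most $D$ are exactly the functions
$$N(x)=N(0)+\sum_{a,k}c_{a,k}\frac{x^a}{p^{k+1}}\pmod 1,\qquad c_{a,k}\in\{0,\dots,p-1\},$$
where $0\ne a\in\{0,\dots,p-1\}^n$, $k\ge0$ and $|a|+k(p-1)\le D$. The coefficients are unique.

## 2. Proof of Theorem 4

In this section $V$ is a finite-dimensional space over an arbitrary field $\mathbb F$. The form $T$ vanishes whenever a few forms of arity at most $d/2$ vanish. We eliminate these equations one arity at a time, starting with the highest. The device of adding partial evaluations to a system of equations also appears in [CY].

### 2.1 Systems and edges

A *$k$-system* $\mathcal U$ is a finite set of multilinear forms on $V$, of arities between $1$ and $k$, closed under permuting arguments. Let $u:V^k\to\mathbb F^m$ list its $m$ forms of arity $k$.

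Let $x=(x_i)$ be a finite indexed family of vectors, possibly with repetitions.

- A set $I$ of indices is *null* if every form in $\mathcal U$ of arity $|I|$ vanishes on $x_I$.
- The family is *admissible* if every set of fewer than $k$ indices is null.
- Its *edges* are its non-null sets of $k$ indices.
- It is *simple* if it is admissible and its edges are pairwise disjoint.

Several families are *orthogonal* if their concatenation is admissible and each edge of the concatenation lies within one of them. This is always meant as a joint condition.

For a finite set $Z\subset V$, let $\mathcal U_Z$ consist of all forms of positive arity obtained from forms in $\mathcal U$ by substituting elements of $Z$ into some, possibly none, of their arguments. It is a $k$-system with the same forms of arity $k$, and $(\mathcal U_Z)_{Z'}=\mathcal U_{Z\cup Z'}$. Directly from the definitions:

> If $z$ is an admissible family of elements of $Z$ and $x$ is $\mathcal U_Z$-admissible, then $x$ and $z$ are orthogonal.

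Unqualified terms always refer to $\mathcal U$.

### 2.2 Batches

Given $L$, we choose orthogonal $k$-tuples, called *blocks*, in successive batches $\mathcal B_1,\dots,\mathcal B_L$.

To construct $\mathcal B_l$, repeatedly add a $k$-tuple that is orthogonal to all blocks chosen so far and whose $u$-value lies outside the span of the $u$-values already in $\mathcal B_l$. Stop when this is impossible.

Each batch has at most $m$ blocks, and each block is an edge. The $u$-values in $\mathcal B_l$ form a basis of a space $\Lambda_l\subseteq\mathbb F^m$. By the stopping rule,
$$x\in V^k\text{ orthogonal to the blocks of }\mathcal B_1,\dots,\mathcal B_l\quad\Longrightarrow\quad u(x)\in\Lambda_l.\tag{1}$$
In particular, $\Lambda_1\supseteq\dots\supseteq\Lambda_L$.

### 2.3 Cancelling an edge

Let $I=\{i_1,\dots,i_k\}$ be an edge of a $d$-tuple $x$. Suppose that $x$ and the blocks $z^1,\dots,z^t$ are orthogonal, and that $u(x_I)=\sum_\beta c_\beta u(z^\beta)$. Define $x'$ by
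$$x'_{i_1}=x_{i_1}-\sum_\beta c_\beta z^\beta_1,\qquad x'_{i_j}=x_{i_j}+\sum_\beta z^\beta_j\quad(2\le j\le k),$$
leaving the other entries unchanged.

Evaluate a form of $\mathcal U$ on $x'_J$ and expand multilinearly. Each term evaluates the form at distinct indices of the concatenation $(x,z^1,\dots,z^t)$. By orthogonality, a term can survive only if $|J|=k$ and its entries all come from $x$ or all come from one block. The latter forces $J=I$, and
$$u(x'_I)=u(x_I)-\sum_\beta c_\beta u(z^\beta)=0.$$
Hence $x'$ is admissible, and its edges are those of $x$ other than $I$.

Let $x^\beta$ be $x$ with $x_I$ replaced by $z^\beta$. For any $d$-linear form $T$, expansion gives
$$T(x')=T(x)-\sum_\beta c_\beta T(x^\beta)+\text{a linear combination of values on mixed tuples}.\tag{2}$$
A *mixed tuple* arises by replacing at least one $x_{i_j}$ by some $z_j^\beta$, without replacing all of $x_I$ by a single block.

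Orthogonality gives three further facts.

- Every mixed tuple is admissible, and its edges are among those of $x$ other than $I$.
- The tuple $x^\beta$ is admissible. Its edges are $I$ and the edges of $x$ disjoint from $I$.
- If $x,z^1,\dots,z^t$ and some further blocks are orthogonal, then every tuple in (2) is orthogonal to those further blocks. For $x'$ this follows from the same expansion.

**Lemma 5.** If a $d$-linear form $T$ vanishes on all simple $d$-tuples, then it vanishes on all $\mathcal U_Z$-admissible $d$-tuples for some $Z$ with $|Z|=O_d(m)$.

*Proof.* Take $L=\binom dk$ batches, and let $Z$ consist of the vectors in their blocks. Call an edge *crowded* if it meets another edge. We show by induction on $l$ that $T(x)=0$ whenever $x$ is admissible, is orthogonal to the blocks of $\mathcal B_1,\dots,\mathcal B_l$, and has at most $l$ crowded edges.

If there are no crowded edges, then $x$ is simple. Otherwise choose a crowded edge $I$. By (1), we can cancel it using $\mathcal B_l$. Every tuple in (2) other than $x$ is orthogonal to the first $l-1$ batches and has at most $l-1$ crowded edges. Thus $T(x)=0$ by induction. The case $l=L$ proves the lemma. ∎

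### 2.4 Raising the order of vanishing

Say that $T$ has *order at least $q$* if it vanishes on all simple $d$-tuples with fewer than $q$ edges. This property persists on passing to $\mathcal U_Z$. Write $\langle s_1,\dots,s_t\rangle$ for the set of sums $\sum_i\sum_{l\ge1}\gamma_l(s_i)*b_{il}$ with symmetric $b_{il}$.

**Lemma 6.** Let $T$ be symmetric and of order at least $q$, where $1\le q\le d/k$. Then there are symmetric $k$-linear forms $s_1,\dots,s_t$ with $t\le m$, a form $S\in\langle s_1,\dots,s_t\rangle$, and a set $Z$ of size $O_d(m)$, such that $T-S$ has order at least $q+1$ for $\mathcal U_Z$.

*Proof.* Suppose that the tuple $x$ in §2.3 is simple with $q$ edges. Then $x'$ and all mixed tuples are simple with fewer than $q$ edges. So (2) becomes the *exchange identity*
$$T(x)=\sum_\beta c_\beta T(x^\beta).\tag{3}$$

Take $q+1$ batches and put $\Lambda=\Lambda_{q+1}$. Define linear maps $\xi_l:\Lambda_l\to V^{\otimes k}$ by
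$$\xi_l(u(z))=z_1\otimes\dots\otimes z_k\qquad(z\in\mathcal B_l).$$
We insert tensors into $T$ by linearity. Let $\mathcal Y$ be the set of edgeless $(d-qk)$-tuples orthogonal to all the blocks. If $d=qk$, it consists of the empty tuple.

*Step 1: a symmetric coefficient.* For $y\in\mathcal Y$, $\lambda_1,\dots,\lambda_q\in\Lambda$ and distinct batch indices $l_1,\dots,l_q$, consider
$$T\bigl(\xi_{l_1}(\lambda_1),\dots,\xi_{l_q}(\lambda_q),y\bigr).\tag{4}$$
We claim that this does not depend on the indices.

Let $l<l'$ be the two indices outside $\{l_2,\dots,l_q\}$. Let $w$ consist of one block from each of $\mathcal B_{l_2},\dots,\mathcal B_{l_q}$, followed by $y$. For $z\in\mathcal B_{l'}$, identity (3) gives $T(z,w)=T(\xi_l(u(z)),w)$. By linearity,
$$T(\xi_{l'}(\lambda),w)=T(\xi_l(\lambda),w)\qquad(\lambda\in\Lambda).$$
Thus (4) is unchanged when $l_1$, or likewise any $l_i$, is replaced by the unused index. These moves connect all choices, because the transpositions $(i\ \ q+1)$ generate the symmetric group on $q+1$ letters.

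Denote the common value by $a_y(\lambda_1,\dots,\lambda_q)$. Independence of the indices and symmetry of $T$ show that $a_y$ is a symmetric $q$-linear form on $\Lambda$.

*Step 2: symmetric generators.* Let $H\subseteq\Lambda^*$ be spanned by the functionals $a_y(\cdot,\lambda_2,\dots,\lambda_q)$, for all $y\in\mathcal Y$ and $\lambda_j\in\Lambda$. Choose a basis from among them,
$$h_i=a_{y^i}(\cdot,\lambda^i_2,\dots,\lambda^i_q),\qquad 1\le i\le t\le m.$$
Define symmetric $k$-linear forms on all of $V$ by
$$s_i(x)=T\bigl(x,\xi_2(\lambda^i_2),\dots,\xi_q(\lambda^i_q),y^i\bigr).$$
Let $Z$ consist of the vectors in the blocks and in $y^1,\dots,y^t$. Then $|Z|=O_d(m)$.

If $x\in V^k$ is $\mathcal U_Z$-admissible, then for each $i$ the tuple $x$, the blocks and $y^i$ are orthogonal. Hence $u(x)\in\Lambda$ by (1), and
$$s_i(x)=h_i(u(x)).\tag{5}$$
Indeed, if $u(x)\ne0$, this is (3) using $\mathcal B_1$. If $u(x)=0$, then $s_i(x)=0$ because $T$ has order at least $q$.

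*Step 3: the correction.* Choose $\mu_1,\dots,\mu_t\in\Lambda$ with $h_i(\mu_j)=\delta_{ij}$. Every functional in $H$ annihilates $\lambda-\sum_ih_i(\lambda)\mu_i$. Applying this in each argument of the symmetric form $a_y$ gives
$$a_y(\lambda_1,\dots,\lambda_q)=\sum_{i_1,\dots,i_q}h_{i_1}(\lambda_1)\cdots h_{i_q}(\lambda_q)\,a_y(\mu_{i_1},\dots,\mu_{i_q}).\tag{6}$$

For a multi-index $\alpha$ with $|\alpha|=q$, let $i_1\le\dots\le i_q$ be the sequence in which $i$ occurs $\alpha_i$ times. Define a symmetric form on all of $V$ by
$$b_\alpha(y)=T\bigl(\xi_1(\mu_{i_1}),\dots,\xi_q(\mu_{i_q}),y\bigr),$$
and put
$$S=\sum_{|\alpha|=q}\gamma_{\alpha_1}(s_1)*\dots*\gamma_{\alpha_t}(s_t)*b_\alpha\ \in\ \langle s_1,\dots,s_t\rangle.$$
Explicitly,
$$S(x)=\sum_{\{I_1,\dots,I_q\}}\ \sum_{i_1,\dots,i_q}s_{i_1}(x_{I_1})\cdots s_{i_q}(x_{I_q})\,b_{\alpha(i_1,\dots,i_q)}(x_{\rm rest}).$$
Here the first sum is over unordered collections of disjoint $k$-sets, and $\alpha(i_1,\dots,i_q)$ records multiplicities.

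Let $x$ be simple for $\mathcal U_Z$. By (5), only collections of edges contribute to $S(x)$. So if $x$ has fewer than $q$ edges, then $S(x)=0=T(x)$.

If $x$ has exactly $q$ edges $I_1,\dots,I_q$, then $y=x_{\rm rest}$ lies in $\mathcal Y$. By (5) and (6),
$$S(x)=a_y\bigl(u(x_{I_1}),\dots,u(x_{I_q})\bigr).$$
Applying (3) successively to $I_j$, using batch $\mathcal B_j$, shows that $T(x)$ has the same value. ∎

### 2.5 Completion of the proof

We may assume $r\ge1$. For $M\ge1$, call a $k$-system *$M$-bounded* if it has at most $M^{k-j+1}$ forms of arity $j$, for each $j$.

From each product in a partition-rank decomposition of $T$, take a factor of arity at most $k_0=\lfloor d/2\rfloor$, together with its permutations. This gives an $O_d(r)$-bounded $k_0$-system for which $T$ has order at least one.

Suppose a symmetric form has order at least one for an $M$-bounded $k$-system $\mathcal U$. Apply Lemma 6 for $q=1,\dots,\lfloor d/k\rfloor$, enlarging the system each time. The remainder then vanishes on all simple tuples, so Lemma 5 applies. Altogether we use $O_d(M)$ generators $s_i$. We obtain a symmetric remainder vanishing on all $\mathcal U_Z$-admissible tuples, where $|Z|=O_d(M)$.

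If $k=1$, every tuple is admissible and the remainder is zero. Otherwise, the forms of arity less than $k$ in $\mathcal U_Z$ make up a $(k-1)$-system for which the remainder has order at least one. The number of its forms of arity $j$ is at most
$$\sum_{i=j}^k2^iM^{k-i+1}|Z|^{i-j}=O_d(M^{k-j+1}).$$
Since $k-j+1\le2(k-j)$, this system is $O_d(M^2)$-bounded.

The parameter is squared $k_0-1$ times, so the total number of generators is $O_d(r^{2^{k_0-1}})$. ∎

## 3. The leading part of a classical polynomial

Return to $V=\mathbb F_p^n$. Let $\mathbb Z_{(p)}$ be the ring of rationals with denominator prime to $p$, and define graded rings
$$\widetilde{\mathcal A}=\mathbb Z_{(p)}[X_1,\dots,X_n]/(X_1^p,\dots,X_n^p),\qquad \mathcal A=\widetilde{\mathcal A}/p\widetilde{\mathcal A}.$$
A polynomial is *reduced* if all its exponents are less than $p$. For classical $P$ of degree at most $j$, let $[P]_j\in\mathcal A_j$ be the degree-$j$ part of its reduced representative. Then $[AB]_{a+b}=[A]_a[B]_b$.

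For homogeneous $F\in\mathcal A$ of degree at least two, let $\operatorname{str}F$ be the least number of *products* summing to $F$. A product always means a product of two homogeneous elements of positive degree. Thus $\operatorname{str}_d(P)=\operatorname{str}[P]_d$.

For $G\in\mathcal A_m$ with $m\ge1$, choose a lift $\widetilde G\in\widetilde{\mathcal A}_m$. Its $p$th power is divisible by $p$. Put
$$\theta(G)=\widetilde G^{\,p}/p\bmod p\ \in\mathcal A_{pm}.$$
The binomial theorem shows that this does not depend on the lift, and that $\theta(F+G)-\theta(F)-\theta(G)$ is a single product. Also $\theta(cG)=c\,\theta(G)$ for $c\in\mathbb F_p$, and $\theta$ annihilates products. By induction, the iterates of $\theta$ satisfy
$$\operatorname{str}\theta^k(F)\le\operatorname{str}F,\qquad \operatorname{str}\bigl(\theta^k(F+G)-\theta^k(F)-\theta^k(G)\bigr)\le2k.\tag{7}$$
The first inequality is used only when $\deg F\ge2$.

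For $F\in\mathcal A_j$, let $\iota F$ be the symmetric form $D_{h_1}\cdots D_{h_j}F$, computed from the reduced representative. It equals the formal derivative $\partial_{h_1}\cdots\partial_{h_j}F$.

**Proposition 7.** Let $F\in\mathcal A_j$ with $j\ge2$ and $\operatorname{PR}(\iota F)\le r$. Then
$$F=E+\theta(G),\qquad \operatorname{str}E=O_j(r^{\kappa_j}).$$
The term $\theta(G)$ is absent unless $j=pm$ with $m\ge2$, in which case $G\in\mathcal A_m$.

*Proof.* Let $\Gamma\subset\mathbb Q[X]$ be the $\mathbb Z_{(p)}$-span of the monomials $X^a/a!$. Taking formal derivatives identifies its degree-$k$ part with the symmetric $k$-linear forms over $\mathbb Z_{(p)}$. Multiplication corresponds to $*$, and $s^l/l!$ corresponds to $\gamma_l(s)$.

Apply Theorem 4 to $\iota F$ and lift all the forms. For a reduced homogeneous lift $\widetilde F$ of $F$, we obtain
$$\widetilde F\equiv\sum_{i,l}\frac{s_i^l}{l!}\,b_{il}\pmod{p\Gamma},$$
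with $O_j(r^{\kappa_j})$ terms. The quotient map $\mathbb Q[X]\to\mathbb Q[X]/(X_1^p,\dots,X_n^p)$ sends $\Gamma$ onto $\widetilde{\mathcal A}$. Consider the image in $\mathcal A$ of a term $(s^l/l!)\,b$.

- If $\deg b>0$, the image is a product. Otherwise $l\ge2$, since $\deg s\le j/2$.
- If $b$ is constant and $l$ is not a power of $p$, some $\binom li$ with $0<i<l$ is prime to $p$. Then $s^l/l!$ is a unit times $(s^i/i!)(s^{l-i}/(l-i)!)$, so the image is again a product.
- If $b$ is constant and $l=pl'$ is a power of $p$, then $p(l'!)^p/l!$ is a unit. So $s^l/l!$ is a unit times $(s^{l'}/l'!)^p/p$, and the image has the form $\theta(G_i)$.

Combine the terms $\theta(G_i)$ into $\theta(\sum G_i)$, at the cost of one product each. This proves the assertion unless $j=p$.

If $j=p$, the terms with constant $b$ are $c_i\gamma_p(\ell_i)$ with $\ell_i$ linear, and $\sum G_i=-\sum c_i\ell_i$. Evaluate the decomposition of $\iota F$ at $(x,\dots,x)$. The left side is $p!F(x)=0$. Every $*$-product of forms of positive arity vanishes there, since $p\mid\binom pi$ for $0<i<p$. Hence $\sum c_i\ell_i(x)^p=0$ for all $x\in V$, and so $\sum G_i=0$. ∎

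The term $\theta(G)$ is necessary. Over $\mathbb F_2$ one has $[S_4]_4=\theta([S_2]_2)$, which is the counterexample of [GT, LMS]. To remove this term for a biased polynomial, we pass through non-classical polynomials.

## 4. A reduction step

### 4.1 Types, weights and the symbol

In (T4), say that $x^a/p^{k+1}$ has *type* $(j,k)$, where $j=|a|$. This type has *degree* $j+k(p-1)$ and *weight* $jp^k$. Put
$$N_{j,k}=\sum_{|a|=j}c_{a,k}X^a\in\mathcal A_j.$$
The types of $N$ are those with $N_{j,k}\ne0$. Order types first by degree and then by $k$, and denote this total order by $\prec$. The *leading type* of a nonconstant $N$ is its largest type. We say that $N$ has weight at most $w$ if all its types do.

Under addition, carries go from type $(j,k)$ to type $(j,k-1)$. Consequently, if a set $\mathcal D$ of types is closed under decreasing either coordinate, the polynomials with types in $\mathcal D$ form a group. On this group $N\mapsto N_{j,k}$ is additive whenever $(j,k+1)\notin\mathcal D$. This applies to initial segments of $\prec$ and to the types of weight at most $w$.

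Fix $w\ge2$. For $N$ of weight at most $w$, define its *symbol*
$$\sigma(N)=\sum_{jp^k=w}(-1)^k\theta^k(N_{j,k})\in\mathcal A_w.$$
Adding a polynomial of weight less than $w$ does not change the symbol. By (7),
$$\operatorname{str}\bigl(\sigma(N+N')-\sigma(N)-\sigma(N')\bigr)=O_w(1).\tag{8}$$

### 4.2 An identity

By Lagrange interpolation, every function $\{0,\dots,p-1\}^n\to\mathbb Z_{(p)}$ is a unique reduced polynomial over $\mathbb Z_{(p)}$. Let $\mathcal P_j$ consist of those whose reduced polynomial has degree at most $j$. For $G\in\mathcal P_j$, let $[G]_j\in\mathcal A_j$ be its degree-$j$ part modulo $p$.

We interpret $G/p^{k+1}$ in $\mathbb R/\mathbb Z$ by first reducing $G$ modulo $p^{k+1}$. Its types are coordinatewise at most $(j,k)$, and its $(j,k)$-component is $[G]_j$.

Reduction modulo the polynomials $X_i(X_i-1)\cdots(X_i-p+1)$ does not raise degree. In top degree it is reduction modulo the $X_i^p$. Thus leading parts multiply as before. Moreover, if $G\in\mathcal P_m$ with $m\ge1$, then
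$$\varphi(G):=(G^p-G)/p$$
takes values in $\mathbb Z_{(p)}$, belongs to $\mathcal P_{pm}$, and satisfies $[\varphi(G)]_{pm}=\theta([G]_m)$.

For $k\ge0$ we have
$$\frac{G^p}{p^{k+2}}=\frac{\varphi(G)}{p^{k+1}}+\frac{G}{p^{k+2}}.\tag{9}$$
The left side is a function of $G/p^{k+1}$, because $a\equiv b\pmod{p^{k+1}}$ implies $a^p\equiv b^p\pmod{p^{k+2}}$. The types $(pm,k)$ and $(m,k+1)$ on the right have equal weight. The signs in $\sigma$ make their contributions cancel.

### 4.3 The reduction

Put $\kappa_1=1$. In the next proposition, implied constants depend only on $p$ and $w$.

**Proposition 8.** Let $N$ have weight at most $w$ and leading type $(j,k)$ of degree $D\ge2$. Suppose that $\|e(N)\|_{U^D}\ge p^{-r}$, where $r\ge1$. Then
$$e(N)=\sum_\nu c_\nu\,e(N^\nu),\qquad \sum_\nu|c_\nu|\le p^{O(r^{\kappa_j})}.$$
Here each $N^\nu$ has weight at most $w$, has only types $\prec(j,k)$, and satisfies
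$$\operatorname{str}\bigl(\sigma(N)-\sigma(N^\nu)\bigr)=O(r^{\kappa_j}).$$

*Proof.* We construct a non-classical polynomial $\Psi$ with the following properties.

1. It has weight at most $jp^k$, its types are $\preceq(j,k)$, and $\Psi_{j,k}=N_{j,k}$.
2. It is a function of $s=O(r^{\kappa_j})$ polynomials $Q_i$ with values in $p^{-k-1}\mathbb Z/\mathbb Z$. Each $Q_i$ has degree less than $D$ and weight less than $jp^k$.
3. $\operatorname{str}\sigma(\Psi)=O(r^{\kappa_j})$.

This suffices. Fourier expansion on $(\mathbb Z/p^{k+1}\mathbb Z)^s$ expresses $e(\Psi)$ as a combination of $p^{(k+1)s}$ phases $e(\sum\nu_iQ_i)$, with coefficients of modulus at most one. Take
$$N^\nu=N-\Psi+\sum_i\nu_iQ_i.$$
The assertions about types and weights follow from properties 1 and 2. The assertion about symbols follows from properties 2 and 3 and (8).

*Case $j=1$.* Here $k\ge1$. Choose $\ell\in\mathcal P_1$ with $[\ell]_1=N_{1,k}$, and set
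$$\Psi=\frac{\ell^p}{p^{k+1}}=\frac{\ell}{p^{k+1}}+\frac{\varphi(\ell)}{p^k}.$$
This is a function of $\ell/p^k$, which gives property 2. The type $(p,k-1)$ has the same degree and weight as $(1,k)$ and precedes it, which gives property 1. Finally $\sigma(\Psi)=0$: either $p^k<w$, or the two contributions cancel.

*Case $j\ge2$.* We first show that
$$\operatorname{PR}(\iota N_{j,k})=O(r).\tag{10}$$
The derivative $T=D_{h_1}\cdots D_{h_D}N$ is independent of the base point and additive in each $h_i$. It therefore takes values in $p^{-1}\mathbb Z/\mathbb Z$, which we identify with $\mathbb F_p$. Since $\mathbb E\,e_p(T)=\|e(N)\|_{U^D}^{2^D}$, (T1) gives $\operatorname{PR}(T)=O(r)$.

As in [TZ], we relate repeated differentiation to multiplication by $p$. The identity $(1+D_h)^p=1$ gives $D_h^p=-pD_h(1+D_hg(D_h))$ for an integer polynomial $g$. Hence
$$D_h^{1+k(p-1)}=(-p)^kD_h\bigl(1+D_hg(D_h)\bigr)^k.$$
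Since $(j,k)$ is the leading type, $p^kN$ equals $N_{j,k}/p$ plus a polynomial of degree less than $j$. It follows that
$$T(\underbrace{h,\dots,h}_{1+k(p-1)},h_2,\dots,h_j)=(-1)^k(\iota N_{j,k})(h,h_2,\dots,h_j).$$

From each product in a decomposition of $T$, select the factor that does not involve the last argument. After the substitution above, these factors become $O(r)$ polynomials in $(h,h_2,\dots,h_{j-1})$. They have degree less than $D$ and vanish at the origin. By (T2), their common zeros have density at least $p^{-O(r)}$. At every such zero, $(\iota N_{j,k})(h,h_2,\dots,h_{j-1},\cdot)$ vanishes. Now (T1) gives (10).

By Proposition 7, we can write
$$N_{j,k}=\sum_{i=1}^t[A_i]_{a_i}[B_i]_{j-a_i}+\theta([G]_m),\qquad t=O(r^{\kappa_j}),$$
with $A_i\in\mathcal P_{a_i}$, $B_i\in\mathcal P_{j-a_i}$ and $0<a_i<j$. Either the last term is absent, in which case we take $G=0$, or $G\in\mathcal P_m$ with $m=j/p\ge2$. Using (9), set
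$$\Psi=\frac{\sum_iA_iB_i}{p^{k+1}}+\frac{G^p}{p^{k+2}}=\frac{\sum_iA_iB_i+\varphi(G)}{p^{k+1}}+\frac{G}{p^{k+2}}.$$

The first expression is a function of the $A_i/p^{k+1}$, the $B_i/p^{k+1}$ and $G/p^{k+1}$. This gives property 2.

In the second expression, the type $(m,k+1)$ has weight $jp^k$ and degree $D-(m-1)(p-1)<D$. This gives property 1.

If $jp^k<w$, then $\sigma(\Psi)=0$. Otherwise
$$\sigma(\Psi)=(-1)^k\bigl(\theta^k(N_{j,k})-\theta^{k+1}([G]_m)\bigr),$$
which has strength at most $t+2k$ by (7). This gives property 3. ∎

## 5. Proofs of Theorem 1 and Corollary 3

**Proof of Theorem 1.** Suppose first that $p>d$. By (T3) and (T1), the form $T=\iota[P]_d$ has partition rank $O_d(r)$. The leading part of $P$ is $T(x,\dots,x)/d!$, so $\operatorname{str}_d(P)=O_d(r)$.

Now let $p\le d$, and take $w=d$. All constants then depend only on $d$. Start with $N^{(0)}=P/p$ and $r_0=r$. Then $N^{(0)}$ has weight at most $d$, and $\sigma(N^{(0)})=[P]_d$.

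Suppose that $N^{(i)}$ has weight at most $d$ and leading type $(j,k)$ of degree at least two, and that $|\mathbb E\,e(N^{(i)})|\ge p^{-r_i}$. By (T3), Proposition 8 applies. Average its expansion over $V$. Some term $N^{(i+1)}$ then satisfies
$$|\mathbb E\,e(N^{(i+1)})|\ge p^{-r_{i+1}},\qquad \operatorname{str}\bigl(\sigma(N^{(i)})-\sigma(N^{(i+1)})\bigr)\le r_{i+1},$$
where $r_i\le r_{i+1}=O_d(r_i^{\kappa_j})$.

The leading type decreases strictly, so each type of weight at most $d$ is used at most once. The process ends at a polynomial of degree at most one. This has weight less than $d$, so its symbol is zero.

Summing the differences of symbols gives $\operatorname{str}[P]_d=O_d(r^c)$, where $c=\prod_{jp^k\le d}\kappa_j$. Since $\sum_{j\le J}\lfloor j/2\rfloor\le J^2/4$,
$$\log_2c\le\sum_{k\ge0}\frac{d^2}{4p^{2k}}\le\frac{d^2}{3}.\qquad∎$$

**Proof of Corollary 3.** Write $d=2^t$ and $\delta=|\mathbb E(-1)^{S_d+R}|$, and assume $\delta>0$. By Lucas' theorem, $S_d(x)$ is the binary digit of $|x|=\sum x_i$ in the $2^t$ place. So $(-1)^{S_d}$ is a function of $|x|\bmod 2d$ that changes sign on adding $d$. Its Fourier expansion therefore uses only odd frequencies. For some odd $a$, the polynomial
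$$N^{(0)}=\frac{a|x|}{2^{t+1}}+\frac R2$$
satisfies $|\mathbb E\,e(N^{(0)})|\ge\delta/d$. It has weight at most $d$. Its only component of weight $d$ is $L=\sum X_i$, of type $(1,t)$.

Run the preceding iteration with $r_0=\log_2(d/\delta)$. A step at a type of weight less than $d$ leaves the components of weight $d$ unchanged. Hence the iteration reaches type $(1,t)$. After that step, the only component of weight $d$ is $\theta(L)=\sum_{i<j}X_iX_j$, of type $(2,t-1)$.

For $n\ge2$ the iteration must reach this type as well. There (10) bounds the rank of the bilinear form $\iota\theta(L)$ by $O_d(r_0^{c_d})$. The matrix of this form is the all-ones matrix minus the identity, which has rank at least $n-1$. Therefore $n=O_d\bigl(\log_2^{c_d}(d/\delta)\bigr)$, as required. ∎

## 6. Proof of Theorem 2

We lower the degrees inside the Gowers inner product one vertex at a time, leaving the original function at one vertex. This is in the spirit of the dual-function arguments of Peluse and Prendiville and of Manners.

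For part (a) we need the following expansion. Let $F$ be classical of degree $j$, where $2\le j<p$, and suppose $\|e_p(F)\|_{U^j}\ge\eta$. By (T1) and division by $j!$,
$$F=\sum_{i=1}^sA_iB_i+R,\qquad s=O_j(\log_p(1/\eta)),$$
where $A_i,B_i,R$ have degree less than $j$. Fourier expansion in the values of the $A_i$ and $B_i$ gives
$$e_p(F)=\sum_\nu c_\nu e_p(F^\nu),\qquad \deg F^\nu<j,\qquad \sum_\nu|c_\nu|\le p^{2s}\le\eta^{-O_j(1)}.\tag{11}$$
For part (b) we use Proposition 8 instead, with $w=kp^k$. This bounds the weight of every non-classical polynomial of degree at most $k$.

We treat both parts together, identifying a classical $F$ with $F/p$. We may assume $d<k$, since otherwise $Q=P$ works. Consider families $(P_\omega)_{\omega\in\{0,1\}^{d+1}}$ of degree at most $k$, with $P_0=P$, such that
$$\Bigl|\mathbb E_{x,h}\,e\Bigl(\sum_\omega(-1)^{|\omega|}P_\omega(x+\omega\cdot h)\Bigr)\Bigr|\ge\eta.\tag{12}$$
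Initially, take every $P_\omega=P$ and $\eta=\delta^{2^{d+1}}$.

Suppose some $P_\omega$ with $\omega\ne0$ has degree $j>d$. By (T3),
$$\|e(P_\omega)\|_{U^j}\ge\|e(P_\omega)\|_{U^{d+1}}\ge\eta.$$
Expand this one factor, using (11) in part (a) and Proposition 8 in part (b). By the triangle inequality, we can replace $P_\omega$ by one term of the expansion and retain (12), with $\eta$ replaced by

- $\eta^{O_k(1)}$ in part (a);
- $\exp\bigl(-C\log_2^C(2/\eta)\bigr)$, for some $C=C(p,k)$, in part (b).

Each replacement lowers the leading type at one vertex. Since $d<k$, there are $O_k(1)$ replacements in total. At the end, $\eta$ satisfies the bound claimed in the theorem, and every $P_\omega$ with $\omega\ne0$ has degree at most $d$.

Choose $h$ for which the average over $x$ in (12) has modulus at least $\eta$, and put
$$Q(x)=-\sum_{\omega\ne0}(-1)^{|\omega|}P_\omega(x+\omega\cdot h).$$
Then $\deg Q\le d$ and $|\mathbb E\,e(P-Q)|\ge\eta$. In part (a) all the polynomials used are classical, so $Q$ is classical. ∎
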